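\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Pv}{\mathbf P}

\begin{document}
\title{An exclusion process with no nontrivial\\ stationary measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct irreducible exclusion processes whose only stationary
measures are the mixtures of the empty and the full configuration. This
answers in the negative the existence problem for stationary measures of
exclusion processes with a general kernel. The examples live on $\Z$ with
jumps of length at most two, and on $\Z^d$, $d\ge2$, with nearest neighbor
jumps. Their nonzero rates can be taken from $\{q,1\}$ for any given
$q\in(0,1)$. The main step is to show that no finite network can hold a
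shock with nonzero current in place. We prove this by coupling, using second
class particles to carry the equilibrium current fluctuations of the
asymmetric simple exclusion process up to the boundary of the network.
\end{abstract}

\section{Introduction}

The exclusion process on an infinite set of sites always has two stationary
measures, the point masses $\delta_{\mathbf 0}$ and $\delta_{\mathbf 1}$ on
the empty and the full configuration. We call their mixtures \emph{trivial}.
Since particles are conserved, one expects further stationary measures in
between. They are known to exist for symmetric, doubly stochastic and
reversible kernels \cite[Chapter VIII]{ips}, and for finite perturbations of
transient symmetric kernels (Jung \cite{jung}). Bramson and Liggett \cite{bl}
determined when a product measure is stationary. The structure of the set of
stationary measures in one dimension is studied in \cite{lig,blm,cl}. Does
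\emph{every} irreducible exclusion process have a nontrivial stationary
measure? We believe that this question goes back to Liggett, and we know of
no earlier answer. Approximation by finite systems does not decide it,
because their stationary measures may converge to a trivial mixture.

We show that the answer is no, even for bounded range and rates arbitrarily
close to symmetric ones. The idea is as follows. On a loop with a driven arc
and a bottleneck, a small current circulates, and a shock separates a nearly
empty part of the arc from a nearly full one. The position of such a shock
fluctuates, as Janowsky and Lebowitz \cite{jl} observed for a ring with a
slow bond. A finite system attached to a very long arc should therefore be
empty or full most of the time. We prove a form of this statement which is
uniform in the rest of the network, and then iterate it. The proof uses
Liggett's coupling \cite{lig}, a comparison of currents in the manner of
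Rezakhanlou's microscopic entropy inequalities \cite{rez}, and the central
limit theorem of Ferrari and Fontes \cite{ff}. We also run an auxiliary
process on the ordered labels of second class particles. This device appears
in Ferrari, Kipnis and Saada \cite{fks}, Bal\'azs \cite{bal}, and Bal\'azs
and Sepp\"al\"ainen \cite{bs}; the use of a blocking measure on the labels is
from \cite{fks,bs}.

\subsection{The model}

A \emph{network} is a countable graph $S$ of bounded degree, with a rate
$c(x,y)\in[0,1]$ for each ordered pair of neighbors. An edge with both rates
zero counts as absent. The network is \emph{irreducible} if any site can be
reached from any other by steps of positive rate. The exclusion process
$\eta_t\in\{0,1\}^S$ has generator
\[
(\mathcal Lf)(\eta)=\sum_{x,y}c(x,y)\,\eta(x)(1-\eta(y))\,
\bigl[f(\eta^{xy})-f(\eta)\bigr],
\]
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged.
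Dividing the rates by the maximal degree and adding holding probabilities
gives a stochastic kernel $p(x,y)$, and changes only the unit of time.

We use the graphical construction. Each pair $(x,y)$ has an independent
Poisson process of \emph{marks} of rate $c(x,y)$. At a mark, a particle at $x$
jumps to $y$ if $y$ is empty. The holes $1-\eta_t$ form the exclusion process
with rates $c(y,x)$; we call this the \emph{particle-hole symmetry}.

Fix $q\in(0,1)$ throughout. An edge is \emph{symmetric} if both of its rates
are $1$. It is \emph{biased from $x$ to $y$} if $c(x,y)=1$ and $c(y,x)=q$. A
\emph{biased path} is a path, numbered by an interval of $\Z$, in which each
edge $e_x=(x,x+1)$ is biased from $x$ to $x+1$ and the interior sites have no
other edges. The instantaneous current across $e_x$ is
\begin{equation}\label{eq:cur}
\begin{split}
j_x(\eta)&=\eta(x)(1-\eta(x+1))-q\,\eta(x+1)(1-\eta(x))\\
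&=(1-q)\,\eta(x)(1-\eta(x+1))+q\,(\eta(x)-\eta(x+1)).
\end{split}
\end{equation}
In a stationary process its mean $J^\eta$ is the same on all edges of the
path.

\subsection{Examples}

Three kinds of networks appear in the proof.

\begin{enumerate}
\item \textbf{The asymmetric simple exclusion process (ASEP)} is the process
on the biased path $\Z$. The Bernoulli product measure $\nu_\rho$ is
stationary for it, with mean current
\[
j(\rho)=(1-q)\rho(1-\rho).
\]

\item \textbf{Networks with leads.} An \emph{in-lead} is a biased path
$\dots,-2,-1,0$, and an \emph{out-lead} is a biased path $0,1,2,\dots$. The
site $0$ is the \emph{base} of the lead, and may have any other edges. The
particle-hole symmetry exchanges the two kinds of leads. A \emph{junction}
consists of a finite irreducible network $G$ and finitely many leads with
bases in $G$, which are otherwise disjoint from $G$ and from each other.

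\item \textbf{Loops.} An $(m,L)$-\emph{loop} is a cycle of length $2m+2L$
made of two arcs. The first has sites $-m,\dots,m$, with every edge biased
from $x$ to $x+1$. The second joins $m$ back to $-m$ by $2L$ symmetric edges.
The site $0$ is the \emph{inner gate}, and the midpoint of the symmetric arc
is the \emph{outer gate}. The two gates are opposite points of the cycle.
\end{enumerate}

\subsection{Stationary measures}

We use the following known facts. Stationary processes are always defined for
all $t\in\mathbb R$.

\medskip\noindent
\textbf{General theory} \cite[Chapters I and VIII]{ips}. Every stationary
measure is a mixture of extremal ones, and an extremal one gives an ergodic
process. A measure $\mu$ is stationary if and only if
$\int\mathcal Lf\,d\mu=0$ for all local $f$. Hence, if networks with a common
degree bound converge locally around chosen roots, then limits of their
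stationary measures are stationary for the limit network. Such limits always
exist along subsequences.

A \emph{coupling} is a finite family of processes which share some of their
Poisson processes, the others being independent. Start it from any joint law,
average over the time interval $[0,T]$, and take a subsequential limit as
$T\to\infty$. The result is a stationary coupling. Any marginal that was
stationary initially is unchanged. If a marginal is extremal, then almost
every ergodic component of the coupling has that same marginal.

\medskip\noindent
\textbf{Liggett's results on ASEP} \cite{lig}, \cite[Section VIII.3]{ips}.
Each $\nu_\rho$ is extremal. Every translation invariant stationary measure is
a mixture of the $\nu_\rho$. For two ASEPs sharing all marks, every
translation invariant stationary measure is concentrated on the \emph{ordered}
pairs, that is, on $\{\eta\le\xi\}\cup\{\eta\ge\xi\}$.

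\medskip\noindent
\textbf{Current fluctuations} \cite{ff}; see \cite{bal} for a wider class of
models. Let $A_t$ be the net number of particles crossing a fixed edge during
$[0,t]$ in ASEP started from $\nu_\rho$. Then
\begin{equation}\label{eq:clt}
\frac{A_t-j(\rho)t}{\sqrt t}\ \Longrightarrow\
N\bigl(0,\ |j'(\rho)|\,\rho(1-\rho)\bigr).
\end{equation}

\subsection{Results}

\begin{tm}[Main]\label{tm:main}
Each of the following classes contains an irreducible network whose only
stationary measures are
$\alpha\delta_{\mathbf 0}+(1-\alpha)\delta_{\mathbf 1}$, $0\le\alpha\le1$.
\begin{itemize}
\item[(a)] Networks on $\Z$ in which every edge has length at most $2$ and is
symmetric or biased.
\item[(b)] For any $d\ge2$, networks on $\Z^d$ in which every edge joins
nearest neighbors and is symmetric or biased. (Some lattice edges are absent.)
\item[(c)] For any $d\ge2$, networks on $\Z^d$ with $c(x,y)>0$ if and only if
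$|x-y|=1$.
\end{itemize}
\end{tm}

The range in (a) and the dimension in (b) and (c) cannot be lowered. Indeed, an
irreducible nearest neighbor network on $\Z$ has a positive solution of
$w(x)c(x,y)=w(y)c(y,x)$, and the product measure with densities $w/(1+w)$ is
then reversible. Since $q$ may be arbitrarily close to $1$, the examples in
(a) and (b) can be uniformly small perturbations of the symmetric process on
the same graph, for which every Bernoulli measure is stationary. In (c) our
rates are not bounded away from zero, and we do not know whether they can be.

Limits of time averages are stationary, so these processes cluster.

\begin{cor}
In the networks of Theorem \ref{tm:main}, for every initial configuration and
all sites $x,y$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\Pv\bigl(\eta_t(x)\ne\eta_t(y)\bigr)\,dt=0.
\]
\end{cor}

The proof rests on two results about leads. Given a stationary law and a lead,
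average the law as seen from the site $x$ of the lead over $1\le|x|\le n$. We
call any subsequential weak limit as $n\to\infty$ a \emph{limit at infinity}.

\begin{pr}\label{pr:dens}
Let $\mu$ be an extremal stationary measure of a network with a lead. Then
there is a $\rho\in[0,1]$ such that $\nu_\rho$ is the only limit at infinity
of $\mu$ along this lead. In particular, the mean current on the lead is
$j(\rho)$.
\end{pr}

We call $\rho$ the \emph{density} of the lead.

\begin{tm}[No standing shock]\label{tm:shock}
Consider an extremal stationary measure of a junction. Suppose that every
in-lead has density less than $1/2$ and every out-lead has density greater
than $1/2$. Then every in-lead has density $0$ and every out-lead has density
$1$.
\end{tm}

When the junction is ASEP itself, this is part of Liggett's classification
\cite{lig}. That proof compares a measure with its translate, which is not
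possible in the presence of $G$.

Section \ref{sc:lead} studies the discrepancies of a coupling along a lead and
proves Proposition \ref{pr:dens}. Section \ref{sc:cur} compares the current of
a lead with that of a stationary ASEP and proves Theorem \ref{tm:shock}.
Section \ref{sc:loop} applies these results to long loops and proves Theorem
\ref{tm:main}.

\section{Coupling along a lead}\label{sc:lead}

In this section nothing is assumed about the network beyond the base of the
lead.

\subsection{The basic coupling}

Let $\eta$ and $\xi$ be two members of a stationary coupling which have a
biased path in common and share the marks on its edges. A site of the path is
\emph{double} if both processes occupy it. It carries a $+$ \emph{discrepancy}
if only $\eta$ occupies it, and a $-$ discrepancy if only $\xi$ does. A mark
from $x$ to $y$ changes the pair in three cases:
\begin{itemize}
\item if $x$ is double and $y$ is not, the two sites exchange their states;
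\item if $x$ carries a discrepancy and $y$ is empty in both processes, the
discrepancy moves to $y$;
\item if $x$ and $y$ carry opposite discrepancies, these annihilate, leaving
$x$ empty and $y$ double.
\end{itemize}
Thus $\eta\wedge\xi$ follows the exclusion rule, and in addition gains a
particle at every annihilation. Put
\[
K(x)=\E\,j_x(\eta\wedge\xi),
\]
and let $a(x)$ be the rate of gains at $x$. For an interior site $x$,
stationarity gives
\begin{equation}\label{eq:mon}
K(x)-K(x-1)=a(x)\ge0.
\end{equation}
Since $|K|\le1$, on a lead $K$ has a limit at the infinite end, and the total
rate of annihilations is finite.

A limit at infinity of the law of $\eta$ is translation invariant and
stationary for ASEP, so it is a mixture of Bernoulli measures. For the same
reason, a limit at infinity of the law of $(\eta,\xi)$ is concentrated on
ordered pairs.

\begin{lm}\label{lm:K}
Let $\int\nu_\rho\,\pi(d\rho)$ be a limit at infinity of the law of $\eta$
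along a lead of either kind, and let $\xi$ be an ASEP with law $\nu_\beta$.
Then
\begin{equation}\label{eq:K}
\lim_{|x|\to\infty}K(x)=\int j(\rho\wedge\beta)\,\pi(d\rho).
\end{equation}
\end{lm}

\begin{proof}
Pass to a further subsequence along which the pair has a limit at infinity.
The left-hand side is the mean of $j_0(\eta\wedge\xi)$ under this limit. Under
the limit, $\eta$ has an empirical density $\rho$ with law $\pi$, and the
spatial averages of $j_x(\eta)$ and $j_x(\xi)$ are $j(\rho)$ and $j(\beta)$.
The pair is ordered, so $\eta\wedge\xi$ is one of the two configurations and
has density $\rho\wedge\beta$. The spatial average of its current is therefore
$j(\rho\wedge\beta)$.
\end{proof}

\subsection{The motion of the discrepancies}

Now let the path be an in-lead, and let the coupling be ergodic. We follow the
discrepancies while they are on the sites $x\le-1$. A discrepancy is either
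\emph{born} at $-1$ through a mark of $e_{-1}$, or has existed since time
$-\infty$. It may \emph{die}, by annihilation or by leaving across $e_{-1}$.
By the rules above, discrepancies keep their order. None travels an infinite
distance in finite time, because in a bounded time interval infinitely many
edges have no mark.

A discrepancy is \emph{incoming} if its position tends to $-\infty$ as
$t\to-\infty$. It is \emph{outgoing} if it never dies and its position tends
to $-\infty$ as $t\to\infty$. With the two signs this gives four types. By
ergodicity, each type occurs with probability $0$ or $1$.

Let $F^\pm(x)$ be the net rate at which $\pm$ discrepancies cross $e_x$ to the
right. These rates differ from $J^\eta-K(x)$ and $J^\xi-K(x)$, respectively,
by at most the rate of annihilations on $e_x$. Their limits as $x\to-\infty$
are therefore
\begin{equation}\label{eq:F}
F^+=J^\eta-K(-\infty),\qquad F^-=J^\xi-K(-\infty).
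\end{equation}

\begin{lm}\label{lm:types}
At most one of the four types occurs. For either sign, $F^\pm>0$ if and only
if incoming $\pm$ discrepancies occur. Moreover, $F^+F^-=0$.
\end{lm}

\begin{proof}
We use repeatedly that a bijection between two jointly stationary point
processes on the time axis preserves the rate, provided it commutes with time
shifts.

Let $x\le-2$. An \emph{arrival} at $e_x$ is a crossing to the right by a
discrepancy which has never crossed $e_x$ before. This discrepancy has been to
the left of $e_x$ since time $-\infty$. A \emph{departure} at $e_x$ is a
crossing to the left by a discrepancy which never crosses $e_x$ again and never
dies. Denote their rates, by sign, by $I^\pm(x)$ and $O^\pm(x)$.

Arrivals are made by incoming discrepancies. Indeed, consider one which arrives
at time $s$. At any time $t<s$, all those which arrive during $(t,s)$ lie
between it and $e_x$, and by ergodicity their number tends to infinity as
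$t\to-\infty$. Conversely, an incoming discrepancy arrives at every
sufficiently distant edge, and if it arrives at $e_x$, then it arrives at $e_y$
for all $y<x$. In particular $I^\pm(y)\ge I^\pm(x)$ for $y<x$. Departures and
outgoing discrepancies are related in the same way.

Suppose that both incoming and outgoing discrepancies occur. Then at some edge
a departure is followed by an arrival. The arriving discrepancy has to pass
the departed one, which is impossible.

Suppose next that incoming discrepancies of both signs occur. Choose $x$ with
$I^+(x),I^-(x)>0$, and list the discrepancies which arrive at $e_x$ in order of
arrival. By ergodicity, consecutive pairs of opposite signs have a rate $r>0$.
For any $y<x$, the listed discrepancies arrive at $e_y$ in the same order.
Each of these pairs thus spans a time interval at $e_y$. These intervals have
rate $r$ and disjoint interiors, so those longer than $T=2/r$ have rate at most
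$r/2$. The number of the remaining intervals which begin during $[0,1]$ has
mean at least $r/2$. It is bounded by the number of marks of $e_y$ during
$[0,1]$, whose second moment is at most $6$. By the Cauchy--Schwarz inequality,
\[
\Pv\bigl(\text{discrepancies of both signs visit $y$ during }[0,T+1]\bigr)
\ge r^2/24
\]
for all $y<x$. Up to an error which vanishes as $y\to-\infty$, this probability
is the mean of a fixed continuous function of the initial pair seen from $y$.
The bound therefore passes to a limit at infinity. There the pair is ordered
and stays ordered, a contradiction. The same argument, with departures in
place of arrivals, excludes outgoing discrepancies of both signs. This proves
the first statement.

Finally, match every crossing of $e_x$ to the right which is not an arrival
with the previous crossing of $e_x$ by the same discrepancy. This is a
bijection onto the crossings to the left which are not last crossings. A last
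crossing to the left is either a departure, or is followed by an annihilation
on an edge $e_y$ with $y\le x$. The rate of these annihilations tends to zero
as $x\to-\infty$. Hence
\[
F^\pm=\lim_{x\to-\infty}\bigl(I^\pm(x)-O^\pm(x)\bigr).
\]
So $F^\pm>0$ requires incoming, and $F^\pm<0$ requires outgoing discrepancies
of that sign. With the first statement this gives $F^+F^-=0$. If incoming
$\pm$ discrepancies occur, then $O^\pm\equiv0$, and $F^\pm>0$ by the
monotonicity of $I^\pm$.
\end{proof}

\subsection{The density at infinity}

\begin{proof}[Proof of Proposition \ref{pr:dens}]
By the particle-hole symmetry it is enough to treat an in-lead. Let $J$ be its
mean current and let $\int\nu_\rho\,\pi(d\rho)$ be a limit at infinity. For
each $\beta\in[0,1]$ take an ergodic stationary coupling of $\mu$ with an ASEP
of law $\nu_\beta$. By \eqref{eq:K}, \eqref{eq:F} and Lemma \ref{lm:types},
\[
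\kappa(\beta):=\int j(\rho\wedge\beta)\,\pi(d\rho)\ \in\ \{J,\ j(\beta)\}.
\]
The function $\kappa$ is Lipschitz, and
$\kappa'(\beta)=j'(\beta)\,\pi((\beta,1])$ for almost every $\beta$. If $\pi$
is not a point mass, there is an open interval on which $j'(\beta)\ne0$ and
$0<\pi((\beta,1])<1$. By continuity, on some subinterval either
$\kappa\equiv J$ or $\kappa\equiv j$. Both contradict the formula for
$\kappa'$.

Hence $\pi=\delta_\rho$, and $j(\rho)=J$. This determines $\rho$ up to the
exchange of $\rho$ and $1-\rho$. For a fixed coupling with $\beta=1/2$, the
number $K(-\infty)=j(\rho\wedge\frac12)$ decides between the two. So $\rho$
does not depend on the subsequence.
\end{proof}

For a general stationary measure, the density of a lead is a function of the
extremal component. Its law $\pi$ gives the unique limit at infinity
$\int\nu_\rho\,\pi(d\rho)$, and \eqref{eq:K} holds with this $\pi$.

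The next lemma says that a nearly full in-lead fills the network. By the
particle-hole symmetry, a nearly empty out-lead empties it.

\begin{lm}\label{lm:jam}
Fix a network with an in-lead. For an extremal stationary measure $\mu$, let
$\rho$ be the density of this lead.
\begin{itemize}
\item[(i)] If $\rho=1$, then every site which can be reached from the lead by
steps of positive rate is occupied $\mu$-a.s.
\item[(ii)] Let the network be irreducible, let $G$ be a finite set of sites and
let $\varepsilon>0$. There is a $\delta>0$, not depending on $\mu$, such that
$\rho\ge1-\delta$ implies $\mu(\eta\equiv1\text{ on }G)\ge1-\varepsilon$.
\end{itemize}
\end{lm}

\begin{proof}
(i) The mean current is zero, so $\E\eta(x)\le\E\eta(x+1)$ on the lead by
\eqref{eq:cur}. The averages of these means tend to $1$ at $-\infty$, so they
all equal $1$. If a site $x$ is a.s.\ occupied and $c(x,y)>0$, then $y$ is
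a.s.\ occupied, since otherwise $x$ would be vacated at a positive rate.

(ii) Let $\mu_n$ be extremal with densities $\rho_n\to1$, and let
$\mu_n\to\mu$. It suffices to show that $\mu=\delta_{\mathbf 1}$. Take
stationary couplings of $\mu_n$ with an ASEP of law $\nu_{1/2}$. For large $n$,
\eqref{eq:mon} and \eqref{eq:K} give $K(x)\ge j(1/2)$ for all $x\le-1$. This
inequality passes to a limit of the couplings. The mean current of $\mu$ is
zero, so its law $\pi$ of densities is concentrated on $\{0,1\}$. By
\eqref{eq:K}, $j(1/2)\,\pi(\{1\})\ge j(1/2)$. Thus $\pi=\delta_1$, and (i)
applies to almost every extremal component of $\mu$.
\end{proof}

\section{The current of a lead}\label{sc:cur}

Fix an extremal stationary measure $\mu$ and an in-lead of density $\rho<1/2$.
We show that the number of particles delivered by the lead differs from the
corresponding number in a stationary ASEP by a tight error.

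\subsection{The absorbed process}\label{sc:abs}

Besides the process $\eta$ with law $\mu$, we run three processes which share
the marks of the lead. The first two are ASEPs $\xi\le\zeta$ with laws
$\nu_\rho$ and $\nu_{1/2}$. They also share their remaining marks with each
other. The third process, $\lambda$, lives on the lead with the base held
empty. Thus a particle of $\lambda$ which jumps from $-1$ to $0$ disappears. We
start with $\lambda=\xi$ on the sites $x\le-1$, and pass to a stationary
coupling by time averaging. The order
\[
\lambda\le\xi\le\zeta
\]
is preserved. Here and below, configurations are compared on the sites
$x\le-1$. Everything in Section \ref{sc:lead} about pairs of processes applies
to $\lambda$ too, as the behavior of the base played no role.

\begin{lm}\label{lm:abs}
The following hold in almost every ergodic component of this coupling.
\begin{itemize}
\item[(i)] $J^\lambda=j(\rho)$.
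\item[(ii)] $\lambda\le\eta$, and the pair $(\eta,\lambda)$ has no incoming
discrepancies.
\item[(iii)] There are random sites $Y_t<0$ such that $\eta_t\le\zeta_t$ on
$(-\infty,Y_t]$ for all $t$, and $Y_t/t\to0$ a.s.\ as $t\to-\infty$.
\end{itemize}
\end{lm}

\begin{proof}
(i) Before time averaging, the net number of particles crossing $e_{-1}$ by
time $t$ is larger for $\lambda$ than for $\xi$ by
$\sum_{x\le-1}(\xi_t(x)-\lambda_t(x))\ge0$. So $J^\lambda\ge j(\rho)$ in the
stationary coupling. On the other hand, in almost every ergodic component $\xi$
has law $\nu_\rho$. A limit at infinity of $\lambda$ is then a mixture of
measures $\nu_\gamma$ with $\gamma\le\rho<1/2$, which gives
$J^\lambda\le j(\rho)$. Hence equality holds in almost every component. We work
in such a component from now on.

(ii) Consider the discrepancies with $\lambda>\eta$. They are never born,
because $\lambda(0)=0$. Suppose that one is present at a site $x$ with positive
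probability. With positive probability, the only marks of
$e_{x-1},\dots,e_{-1}$ during the next unit of time are marks to the right on
$e_x,\dots,e_{-1}$, in an order which empties $\lambda$ on $[x,-1]$. The
discrepancy then dies. So these discrepancies die in $[x,-1]$ at a positive
rate. By stationarity, their net rate of crossing $e_y$ is bounded below by a
positive constant for all $y<x$.

This net rate is at most $2\,\Pv(\xi>\eta\text{ at }y\text{ or }y+1)$, since
$\lambda\le\xi$. But a limit at infinity of $(\eta,\xi)$ is ordered and has
both marginals equal to $\nu_\rho$, so it is concentrated on $\{\eta=\xi\}$.
This is a contradiction, and therefore $\lambda\le\eta$. For the pair
$(\eta,\lambda)$ we now have $F^+=J^\eta-J^\lambda=0$. By Lemma
\ref{lm:types} it has no incoming discrepancies.

(iii) For the pair $(\eta,\zeta)$, \eqref{eq:K} and \eqref{eq:F} give
$F^-=j(1/2)-j(\rho)>0$. By Lemma \ref{lm:types}, incoming $-$ discrepancies
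occur and incoming $+$ discrepancies do not. Fix an edge at which arrivals have
a positive rate. Let $Y_t$ be the position at time $t$ of the discrepancy which
is the next to arrive at that edge. Any discrepancy to the left of it has been
to the left of it since time $-\infty$. It is therefore incoming, and has sign
$-$. Thus $\eta_t\le\zeta_t$ on $(-\infty,Y_t]$.

By the ergodic theorem, the waiting time from $t$ until the next arrival is
$o(|t|)$ as $t\to-\infty$. To reach the fixed edge from distance $k$ or more, a
discrepancy needs successive marks on $k$ specified edges. In a given time
interval of length $s$ this has probability at most $(2s)^k/k!$. Apply this to
the intervals $[-n,-n+\varepsilon n]$ with $k=\lceil20\varepsilon n\rceil$. The
Borel--Cantelli lemma gives $\limsup_{t\to-\infty}|Y_t/t|\le20\varepsilon$ for
every $\varepsilon>0$.
\end{proof}

\subsection{Exclusion on the second class particles}

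We call the discrepancies of $(\eta,\lambda)$ \emph{second class particles},
and those of $(\zeta,\lambda)$ \emph{slots}. Far from the base, second class
particles sit in slots and hop between them. The slots flow toward the base at
a positive rate, and this confines the second class particles.

\begin{pr}\label{pr:fin}
Almost surely,
\[
N^\eta_t:=\sum_{x\le-1}\bigl(\eta_t(x)-\lambda_t(x)\bigr)<\infty,\qquad
N^\xi_t:=\sum_{x\le-1}\bigl(\xi_t(x)-\lambda_t(x)\bigr)<\infty.
\]
\end{pr}

\begin{proof}
We treat $\eta$. Lemma \ref{lm:abs} and the argument below use only that
$\eta$ follows the marks of the lead and has the limit $\nu_\rho$ at infinity,
so they apply to $\xi$ as well. We work in an ergodic component for which Lemma
\ref{lm:abs} holds.

\smallskip\noindent
\emph{Labels.} The slots have mean current $v=j(1/2)-j(\rho)>0$. In particular
there are infinitely many of them, by Lemma \ref{lm:types}. Label them from
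left to right by consecutive integers, each slot keeping its label while it
lives. Let $n_t$ be the label of the rightmost slot, with $n_0=0$. It increases
by one at a birth and decreases by one at a death, so $n_t/|t|\to v$ as
$t\to-\infty$ by the ergodic theorem. Put
\[
g_t=n_t-|Y_t|-1,\qquad\text{so that}\qquad g_t/|t|\to v\quad(t\to-\infty).
\]
The slots with labels at most $g_t$ lie in $(-\infty,Y_t-2]$. At these slots
and at their neighboring sites we have $\lambda\le\eta\le\zeta$. Consequently,
when such a slot moves, it takes its $\eta$-value along. This value changes
only at a \emph{swap mark}, by which we mean a mark of an edge with slots at
both ends. A swap mark acts on the two $\eta$-values by the exclusion rule.

\smallskip\noindent
\emph{The comparison process.} Swap marks do not change $(\lambda,\zeta)$.
Whether a mark is a swap mark is decided by the state of $(\lambda,\zeta)$ just
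before it. We may therefore draw the swap marks from a second, independent
family of Poisson processes without changing the joint law. It follows that,
given the whole path of $(\lambda,\zeta)$, the swap marks from label $k$ to
$k+1$ and from $k+1$ to $k$, for $k\in\Z$, are independent Poisson processes.
Their rates are $1$ and $q$ while these two slots are adjacent, and zero
otherwise.

Let $b_t\in\{0,1\}^\Z$ follow the exclusion rule on the labels, driven by the
swap marks. The product measure with
\begin{equation}\label{eq:block}
\Pv(b(k)=1)=\frac1{1+q^k},\qquad k\in\Z,
\end{equation}
satisfies detailed balance for each pair $(k,k+1)$ separately. Start $b$ at time
$-T$ from this measure, independently of everything else. Then, given the path
of $(\lambda,\zeta)$, it has the law \eqref{eq:block} at all later times. The
joint laws of $(\lambda,\zeta)$, the swap marks after time $-T$, and $b$ are
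consistent in $T$. On an enlarged probability space we thus obtain $b_t$ for
all $t\in\mathbb R$. Almost surely every $b_t$ has a leftmost particle.

If $b$ has a hole at a label $\ge k$ during a given unit time interval, then
either it has one at the start, or a hole moves from $k-1$ to $k$ during the
interval. The probability of this is at most $q^k/(1-q)+q^k$. By the
Borel--Cantelli lemma there is a finite random time $t_0<0$ such that
\begin{equation}\label{eq:full}
g_t\ge v|t|/2\quad\text{and}\quad b_t(k)=1\ \text{ for all }k\ge v|t|/2,
\qquad\text{whenever }t\le t_0.
\end{equation}

\smallskip\noindent
\emph{The comparison.} The rest of the argument is pathwise. Let $P$ be a second
class particle alive at time $t_0$. There is a time $s\le t_0$ at which $P$ is
alive and all slots at or to the right of $P$ have labels at least $v|s|/2$.
Indeed, if $P$ was born, its time of birth will do. Otherwise $P$ lies in a fixed
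bounded set at arbitrarily early times, since it is not incoming, and we use
$n_s/|s|\to v$.

For $t\in[s,t_0]$, let $\sigma_t(k)=1$ if the slot $k$ exists and contains $P$
or a second class particle to the right of $P$. Let $\sigma_t(k)=0$ otherwise.
We claim that
\begin{equation}\label{eq:dom}
\sum_{k\le n}\sigma_t(k)\le\sum_{k\le n}b_t(k)
\qquad\text{for all }n\in\Z,\ t\in[s,t_0].
\end{equation}
At time $s$ we have $\sigma_s\le b_s$ by \eqref{eq:full}. During $[s,t_0]$ the
left-hand side vanishes for all sufficiently negative $n$. For $n\ge g_t$ the
inequality follows from the one for $n-1$, again by \eqref{eq:full}. Hence only
finitely many values of $n$ and finitely many marks need to be checked.

Suppose that \eqref{eq:dom} holds just before a mark at time $t$, and write
$g=g_{t-}$. For $n<g$, the two sides can change only at a swap mark between $n$
and $n+1$. Such a mark moves each side by at most one, in the same direction. So
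only the case of equality at $n$ needs attention. In that case the inequalities
at $n-1$ and $n+1$ give, before the mark,
\[
\sigma(n)\ge b(n),\qquad\sigma(n+1)\le b(n+1).
\]
If the left-hand side increases, then $(\sigma(n),\sigma(n+1))=(0,1)$. Hence $b$
has the same values there and makes the same jump. If the right-hand side
decreases, then $(b(n),b(n+1))=(1,0)$, and hence $\sigma$ has the same values.
The slot $n+1$ is then to the right of $P$, so it contains no second class
particle, and $\sigma$ makes the same jump. Thus \eqref{eq:dom} is preserved for
$n<g$. It follows for $n\ge g$ because $b_t(k)=1$ for $k\ge g$. This proves the
claim.

By \eqref{eq:dom}, if $P$ is in a slot at time $t_0$, then the label of this slot
is at least the position of the leftmost particle of $b_{t_0}$. This bound does
not depend on $P$. All second class particles in $(-\infty,Y_{t_0}]$ are in
slots, so $N^\eta_{t_0}<\infty$. Only finitely many second class particles are
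born or die in a bounded time interval. Hence $N^\eta_t<\infty$ for all $t$.
\end{proof}

\subsection{Current fluctuations at a junction}

Let $A^\eta_t$, $A^\xi_t$ and $A^\lambda_t$ be the net numbers of particles which
cross $e_{-1}$ during $[0,t]$ in the three processes. Conservation of particles
gives $A^\eta_t-A^\lambda_t=N^\eta_0-N^\eta_t$, and likewise for $\xi$. Therefore
\begin{equation}\label{eq:tight}
A^\eta_t-A^\xi_t=(N^\eta_0-N^\eta_t)-(N^\xi_0-N^\xi_t).
\end{equation}
By Proposition \ref{pr:fin} and stationarity, this family of random variables is
tight in $t$.

\begin{proof}[Proof of Theorem \ref{tm:shock}]
Carry out the construction of Subsection \ref{sc:abs} for all leads at once,
applying it to the holes on the out-leads. The lead $i$ receives a process
$\xi^i$ of density $\rho_i<1/2$. Here $\rho_i$ is the particle density for an
in-lead and the hole density for an out-lead. Start the $\xi^i$ independently.
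Different leads have disjoint sets of edges, so these processes use independent
marks. They are therefore independent stationary ASEPs, also in the coupling
obtained by time averaging.

The net number of particles entering $G$ during $[0,t]$ is at most $|G|$ in
absolute value. By \eqref{eq:tight}, the family $\sum_i\pm A^{\xi^i}_t$ is then
tight, where the sign is $+$ for in-leads and $-$ for out-leads. The terms are
independent and satisfy \eqref{eq:clt}. Dividing by $t$ shows that
$\sum_i\pm j(\rho_i)=0$. Dividing by $\sqrt t$ then shows that
\[
\sum_i|j'(\rho_i)|\,\rho_i(1-\rho_i)=0.
\]
Since $\rho_i<1/2$, every $\rho_i$ is zero.
\end{proof}

\section{The chain of loops}\label{sc:loop}

We now show that a long loop forces the network behind it to be empty or full
with a probability bounded away from zero, and iterate this step.

\subsection{Enclosing a finite network}

Fix a degree bound $\Delta$ for all networks in this subsection. Let $G$ be a
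finite irreducible network with one or two chosen sites, which may coincide. We
say that a network \emph{encloses $G$ by $(m,L)$-loops} if the following hold.
\begin{itemize}
\item It contains $G$ and, for each chosen site, an $(m,L)$-loop with that site
as its inner gate.
\item Apart from the inner gates, the loops are disjoint from $G$ and from each
other.
\item Every other edge meets the union of $G$ and the loops at outer gates only,
if at all.
\end{itemize}
The rest of the network is arbitrary.

\begin{pr}\label{pr:loop}
There are $m$ and $L$ such that every stationary measure $\mu$ of every network
enclosing $G$ by $(m,L)$-loops satisfies
\[
\mu(\eta\text{ is constant on }G)\ge1/4.
\]
\end{pr}

\begin{proof}
Let $\Gamma$ be the junction obtained from $G$ by attaching one in-lead and one
out-lead for each chosen site. It is irreducible and has at most four leads. Use
Lemma \ref{lm:jam}(ii) and its particle-hole counterpart to choose
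$\delta\in(0,1/2)$ which works for $\varepsilon=1/8$ and for all leads of
$\Gamma$. Then choose $L$ with
\[
\frac4{L\,j(\delta)}\le\frac18.
\]
Suppose that no $m$ works with this $L$. For each $m$ take an enclosing network
and a stationary measure $\mu_m$ which violate the bound. Along a subsequence we
have two local limits.
\begin{itemize}
\item Seen from $G$, the measures converge to a stationary measure $\mu$ of
$\Gamma$, with $\mu(\eta\text{ is constant on }G)\le1/4$.
\item Seen from the outer gate of the first loop, they converge to a stationary
measure $\mu'$ of some network $\Gamma'$. This network contains the symmetric
arc, with an out-lead based at its end $-m$ and an in-lead based at its end $m$.
\end{itemize}

Each half of a loop is a path between the gates whose interior sites have no
other edges. The mean current of $\mu_m$ is constant along it. On a symmetric
edge this current is the difference of the mean occupations of the two ends.
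Summing over the $L$ symmetric edges shows that it is at most $1/L$. Hence every
lead of $\Gamma$ has mean current at most $1/L$ under $\mu$.

Divide the extremal components of $\mu$ into three classes.
\begin{enumerate}
\item Some lead has density in $(\delta,1-\delta)$. That lead has current at
least $j(\delta)$, and currents of leads are never negative. So this class has
weight at most $4/(Lj(\delta))\le1/8$.
\item The component is not in the first class, and some in-lead has density at
least $1-\delta$ or some out-lead has density at most $\delta$. By the choice of
$\delta$, $\eta$ is then constant on $G$ with probability at least $7/8$.
\item All in-leads have density at most $\delta$ and all out-leads have density
at least $1-\delta$. By Theorem \ref{tm:shock} these densities are $0$ and $1$,
respectively.
\end{enumerate}
Let $w$ be the weight of the third class. We show that $w\le1/2$.

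Take a stationary coupling of $\mu_m$ with an ASEP of law $\nu_\beta$,
$0<\beta<1/2$, along the biased path $-m,\dots,0$ of the first loop. By
\eqref{eq:mon}, $K(-m+k)\le K(-k)$ for $1\le k\le m/2$. Let $m\to\infty$ along a
subsequence on which the couplings converge at both ends of the path. Then let
$k\to\infty$ and apply \eqref{eq:K} at both ends. We obtain
\[
\int j(\rho\wedge\beta)\,\pi'(d\rho)\le\int j(\rho\wedge\beta)\,\pi(d\rho).
\]
Here $\pi'$ is the law of the density of the out-lead under $\mu'$, and $\pi$ is
that of the corresponding in-lead under $\mu$. Divide by $j(\beta)$ and let
$\beta\downarrow0$. By bounded convergence, $\pi'((0,1])\le\pi((0,1])$, and so
\[
\pi'(\{0\})\ge\pi(\{0\})\ge w.
\]
By the particle-hole counterpart of Lemma \ref{lm:jam}(i), the extremal components
of $\mu'$ in which the outer gate is a.s.\ empty have weight at least $w$. Apply
the same argument to the holes on the path $0,\dots,m$. It shows that the
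components in which the outer gate is a.s.\ occupied also have weight at least
$w$. These two sets of components are disjoint, so $w\le1/2$.

The second class therefore has weight at least $3/8$, and
\[
\mu(\eta\text{ is constant on }G)\ge\frac38\cdot\frac78>\frac14,
\]
a contradiction.
\end{proof}

\begin{cor}\label{cor:weak}
With these $m$ and $L$, there is a $\theta\in(0,1]$ with the following property.
If a network is obtained from one enclosing $G$ by $(m,L)$-loops by adding edges
with rates at most $\theta$, then each of its stationary measures satisfies
$\mu(\eta\text{ is constant on }G)\ge1/5$.
\end{cor}

\begin{proof}
Otherwise take counterexamples with $\theta\to0$, and pass to a local limit around
$G$. The added edges disappear in the limit, which therefore encloses $G$. This
contradicts Proposition \ref{pr:loop}.
\end{proof}

\subsection{Construction of the examples}

\begin{proof}[Proof of Theorem \ref{tm:main}]
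In each case we build finite irreducible networks $G_0\subset G_1\subset\cdots$
which exhaust the lattice. Every stationary measure of their union will satisfy
\begin{equation}\label{eq:fifth}
\mu(\eta\text{ is constant on }G_k)\ge1/5\qquad\text{for all }k.
\end{equation}

(a) Take $\Delta=4$ and $G_0=\{0\}$. Suppose that $G_k$ has been defined on
$[-R,R]$. Apply Proposition \ref{pr:loop} with the chosen sites $\pm R$ to get $m$
and $L$, and put $R'=R+2(m+L)-1$. The edges
\[
\{x,x+2\}\quad(R\le x\le R'-2),\qquad\{R,R+1\},\qquad\{R'-1,R'\}
\]
form a cycle of length $2(m+L)$ through all sites of $[R,R']$. The sites $R$ and
$R'$ are opposite on it. Make this cycle an $(m,L)$-loop with inner gate $R$ and
outer gate $R'$, and put its mirror image on $[-R',-R]$. This defines $G_{k+1}$ on
$[-R',R']$. Later edges meet $G_{k+1}$ only at $\pm R'$. So the union encloses every
$G_k$ by the required loops, and \eqref{eq:fifth} holds.

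(b) and (c) Take $\Delta=2d$. The network $G_k$ will consist of a cube $[-R,R]^d$
and the site $u=(R+1,0,\dots,0)$, joined to the cube by a symmetric edge. Start
with $R=0$. Given $G_k$, apply Proposition \ref{pr:loop} and Corollary
\ref{cor:weak} with the single chosen site $u$ to get $m$, $L$ and $\theta$. The
perimeter of the rectangle
\[
[R+1,R+m+L]\times\{0,1\}\times\{0\}^{d-2}
\]
is a cycle of length $2(m+L)$. Make it an $(m,L)$-loop with inner gate $u$. Its
outer gate is $(R+m+L,1,0,\dots,0)$.

Put $R'=R+m+L+2$, and let $W$ be the set of sites of $[-R',R']^d$ which lie neither
in $G_k$ nor on the loop. The set $W$ is connected. Indeed, it contains the
boundary of the new cube, and each of its sites is joined to that boundary by a
segment in $W$ parallel to the second axis. Make all lattice edges within $W$
symmetric, and also one edge from the outer gate to $W$. Give the lattice edges of
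the new cube which are still unassigned the rate $0$ in case (b), and the rate
$\theta$ in both directions in case (c). Adding the site $(R'+1,0,\dots,0)$
completes the irreducible network $G_{k+1}$.

Every lattice edge which meets $G_k$ or the loop lies in the new cube. So in case
(b) the union encloses $G_k$ by the required loop. In case (c) it does so up to
added edges of rate $\theta$. Again \eqref{eq:fifth} holds.

In all three cases, letting $k\to\infty$ in \eqref{eq:fifth} gives
$\mu(\{\mathbf 0,\mathbf 1\})\ge1/5$ for every stationary measure $\mu$. Suppose that
some stationary $\mu$ had $\mu(\{\mathbf 0,\mathbf 1\})<1$. Subtracting its atoms at
$\mathbf 0$ and $\mathbf 1$, which are themselves stationary, and normalizing would
give a stationary measure with no mass on $\{\mathbf 0,\mathbf 1\}$. This is
impossible, so every stationary measure is trivial.
\end{proof}

\end{document}
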